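\documentclass[reqno,12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Om{\Omega}
\def\ve{\varepsilon}
\def\E{\mathcal{E}}
\def\A{\mathcal{A}}
\def\W{\mathcal{W}}
\def\Sp{\mathcal{S}}
\def\hh{\mathbf{h}}
\def\nn{\mathbf{n}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Regularity up to the boundary of semi-stable solutions of reaction equations involving the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonnegative semi-stable solutions of $-\Delta_pu=f(u)$ with zero Dirichlet data in an arbitrary smooth bounded domain of $\R^n$. For $p\ge2$ we prove a global H\"older estimate in the optimal range $n<p+4p/(p-1)$, for every locally Lipschitz $f$, and sharp Morrey estimates in all higher dimensions. For $f\ge0$ we show that the optimal range persists when $p$ is slightly below $2$. For the remaining $p<2$ we reach $n\le5p$.

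As a consequence, the extremal solution is an energy solution for all $n$ and $p$, and it is bounded in the ranges above. No convexity is required of the domain or of the nonlinearity.
\end{abstract}

\section{Introduction}

This paper deals with a priori estimates for the problem
\begin{equation}\label{problem}
-\Delta_pu=f(u)\ \text{ in }\Om,\qquad u\ge0\ \text{ in }\Om,\qquad u=0\ \text{ on }\partial\Om,
\end{equation}
where $p>1$, $n\ge2$, $\Om\subset\R^n$ is a smooth bounded domain, and $f:\R\to\R$ is locally Lipschitz. By a solution we mean a weak solution in $C^1(\overline\Om)$. Bounded weak solutions in $W^{1,p}_0(\Om)$ have this regularity \cite{Lie}.

Cabr\'e, Capella, and Sanch\'on \cite{CCS} proved that radially decreasing semi-stable solutions in a ball are bounded, whatever the nonlinearity, as long as
$$
n<n_p:=p+\frac{4p}{p-1}.
$$
For $p\ge2$ we obtain the corresponding estimate in every domain, with no symmetry and no hypothesis on $f$. We also obtain the sharp range for some $p<2$.

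\begin{definition}\label{def}
A solution $u$ is \emph{semi-stable} in $\Om$ if
$$
Q(\xi):=\int\Big\{|\nabla u|^{p-2}\Big(|\nabla\xi|^2+(p-2)\frac{(\nabla u\cdot\nabla\xi)^2}{|\nabla u|^2}\Big)-f'(u)\xi^2\Big\}dx\ge0
$$
for all $\xi\in C^1_c(\Om\cap\{\nabla u\ne0\})$.
\end{definition}

Only perturbations supported away from the critical set are used, and there $f'(u)$ is defined almost everywhere. The notions of stability in \cite{CS,CMS} imply this one. To state the result we extend $u$ by zero outside $\Om$ and put
$$
a_*:=2+2\sqrt{\frac{n-1}{p-1}}.
$$

\begin{theorem}\label{thm1}
There is an absolute constant $p_0\in(1,2)$ with the following property. Let $u$ be a semi-stable solution of \eqref{problem}. Below, $\alpha>0$ depends only on $n$ and $p$, and $C$ only on $p$ and $\Om$.

{\rm(a)} If $p\ge2$ and $n<n_p$, or if $1<p<2$ and $n\le5p$, then
\begin{equation}\label{holder}
\|u\|_{C^\alpha(\overline\Om)}\le C\|\nabla u\|_{L^p(\Om)}.
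\end{equation}

{\rm(b)} If $f\ge0$, then \eqref{holder} also holds for $p_0<p<2$ and $n<n_p$.

{\rm(c)} Assume that $p\ge2$ and $n\ge n_p$, or that $3/2<p<2$ and $n\ge1+9(p-1)/(2p-3)^2$. Then, for all $x\in\R^n$ and $0<r\le1$,
\begin{equation}\label{morrey}
\int_{B_r(x)}|\nabla u|^p\le Cr^{a_*}\int_\Om|\nabla u|^p
\end{equation}
and
\begin{equation}\label{means}
\frac1{|B_r|}\int_{B_r(x)}u\le C\|\nabla u\|_{L^p(\Om)}\cdot
\begin{cases}1+|\log r|&\text{if }n=n_p,\\ r^{-(n-p-a_*)/p}&\text{if }n>n_p.\end{cases}
\end{equation}
If $n=n_p$, also $[u]_{\rm BMO(\R^n)}\le C\|\nabla u\|_{L^p(\Om)}$.

{\rm(d)} If $f$ is nonnegative and nondecreasing, then for all $n$ and $p$
$$
\|\nabla u\|_{L^{pn/(n-1)}(\Om)}\le C\|u\|_{L^1(\Om)}.
$$
\end{theorem}

The range $n<n_p$ and the exponent $a_*$ are optimal; see Example~\ref{ex}. For radially decreasing $u$, \eqref{means} gives the pointwise bounds of \cite{CCS} in the sharp form due to Navarro and Villegas \cite{NV}.

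Let us compare with what was known without symmetry. For $p=2$, Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} proved the interior H\"older estimate for $n\le9$ and $f\ge0$. Their boundary estimate requires $f$ to be nonnegative, nondecreasing, and convex, and Cabr\'e \cite[\S3.5.5]{C} asks whether this can be relaxed. Interior endpoint estimates for $n\ge10$ are due to Peng, Zhang, and Zhou \cite{PZZ}. Recently Huang, Zhou, and Zou \cite{HZZ} removed the sign condition from the interior theory for $p=2$. They also announce a paper on the boundary problem for semilinear equations, which we have not seen.

For $p\ne2$ the closest work is that of Cabr\'e, Miraglio, and Sanch\'on \cite{CMS}, extended to variable coefficients by Luo \cite{Luo}. It gives an interior H\"older estimate for $f\ge0$, when $p\ge2$ and $n<n_p$, or $p<2$ and $n<5p$. Global bounds follow there only in strictly convex domains. Four problems are left open in \cite{CMS}: boundary regularity, the sign of $f$, the critical dimension, and the optimal range for $p<2$. Theorem~\ref{thm1} settles the first three for $p\ge2$, and the fourth for $p>p_0$. Note that $5p<10<n_p$ for every $p<2$, so the range of \cite{CMS} is not optimal for any such $p$.

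The key estimate, for a ball centered at an interior or a boundary point, is
\begin{equation}\label{key}
\int_{B_1}|\nabla u|^p|x|^{p-n}\,dx\le C\int_{B_1}|\nabla u|^p\,dx .
\end{equation}
The test function $(x\cdot\nabla u)|x|^{(p-n)/2}$ of \cite{CFRS,CMS} controls only the radial part of the gradient. At boundary points we recover the full gradient from two Pohozaev-type identities in which $f$ does not appear. At interior points we adapt an idea of \cite{HZZ} and conclude with a Bochner formula. Part (b) needs a different argument, because the test function gives an integrand that changes sign. We show that in the borderline case $p=2$, $n=10$, a limit of solutions for which it is neutral solves a \emph{wave} equation on $\R\times S^9$. The frequencies of this equation are nonresonant, and this forces the limit to be radial.

We apply these estimates to the problem
\begin{equation}\label{gelfand}
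-\Delta_pu=\lambda f(u)\ \text{ in }\Om,\qquad u>0\ \text{ in }\Om,\qquad u=0\ \text{ on }\partial\Om,
\end{equation}
where
\begin{equation}\label{hypf}
f\in C^1([0,\infty))\text{ is increasing},\qquad f(0)>0,\qquad\lim_{t\to\infty}f(t)/t^{p-1}=\infty .
\end{equation}
By \cite{CS}, there is $\lambda^*\in(0,\infty)$ such that \eqref{gelfand} has a minimal solution $u_\lambda\in C^1(\overline\Om)$ for $0<\lambda<\lambda^*$, and no bounded solution for $\lambda>\lambda^*$. The $u_\lambda$ are semi-stable and increase with $\lambda$. Let $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$.

\begin{theorem}\label{thm2}
Let $\Om$ be any smooth bounded domain, $p>1$, and assume \eqref{hypf}. Then
$$
\sup_{0<\lambda<\lambda^*}\big(\|\nabla u_\lambda\|_{L^{pn/(n-1)}(\Om)}+\|f(u_\lambda)\|_{L^1(\Om)}\big)<\infty,
$$
and $u^*\in W^{1,p}_0(\Om)$ is a weak solution of \eqref{gelfand} for $\lambda=\lambda^*$, with $f(u^*)\in L^1(\Om)$. It satisfies the estimates of Theorem~{\rm\ref{thm1}}. In particular, $u^*\in C^1(\overline\Om)$ if $p>p_0$ and $n<n_p$, or if $p<2$ and $n\le5p$.
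\end{theorem}

This was proved in \cite{CCS} for the ball, with $W^{1,p}$ bounds and the range $n<n_p$ for all $p$. For $p\neq2$, the boundedness result of \cite{CMS} assumes convexity conditions on both $\Om$ and $f$. In general domains, and under a convexity condition on $f$, Sanch\'on \cite{S1,S2} obtained $n<p+p/(p-1)$ for $p\ge2$, and $n\le p+\frac{2p}{p-1}(1+\sqrt{2-p})$ for $p<2$. For such $f$ the last bound is better than $5p$ when $p<7/4$.

\begin{example}\label{ex}
Let $\Om=B_1$. If $n\ge n_p$ and $f(u)=e^u$, then $u^*=-p\log|x|$ by \cite{GPP}. If $n>n_p$, there is a power $f(u)=(1+u)^q$ for which $u^*=|x|^{-(n-p-a_*)/p}-1$; see \cite{CS,CCS}. Thus \eqref{holder} fails for $n\ge n_p$, and the rates in \eqref{morrey} and \eqref{means} are attained.
\end{example}

\begin{remark}
The proofs are local. For a semi-stable solution in $B_1$, with no sign or boundary condition, they bound $[u]_{C^\alpha(B_{1/2})}$ by $\|\nabla u\|_{L^p(B_1)}$ under the hypotheses of (a) or (b), and give \eqref{morrey} in $B_{1/2}$ under those of (c).
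\end{remark}

\begin{remark}
One expects \eqref{holder} for all $p>1$ and $n<n_p$. We do not prove this. The case $p\le p_0$, $5p<n<n_p$ remains open, and $p_0$ comes from a compactness argument and is not explicit. Nor do we reach, without symmetry, the optimal Lebesgue exponents $q_0$ and $q_1$ of \cite{CCS}.
\end{remark}

Section~\ref{s2} contains the local estimates and proves \eqref{key} in the range of part (a). Section~\ref{s3} proves it in the range of part (b). Theorems~\ref{thm1} and~\ref{thm2} are deduced in Sections~\ref{s4} and~\ref{s5}.

\section{Estimates for semi-stable solutions}\label{s2}

A \emph{local solution} is a semi-stable solution $u\in C^1(\overline D)$ of $-\Delta_pu=f(u)$ in $D$, in one of two situations.
\begin{itemize}
\item \emph{Interior case:} $D=B_1$, $\Gamma=\emptyset$, and $\sigma=0$.
\item \emph{Boundary case:} $D=B_1\cap\{x_n>\varphi(x')\}$ and $\Gamma=B_1\cap\{x_n=\varphi(x')\}$. Here $\varphi$ is smooth, $\varphi(0)=|\nabla\varphi(0)|=0$, and $|D^2\varphi|\le\sigma\le1$. Moreover $u\ge0$ in $D$ and $u=0$ on $\Gamma$.
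\end{itemize}
If $c>0$ and $R\le1$, then $cu(Rx)$ is a local solution for another $f$, with $\sigma$ replaced by $R\sigma$. We write
$$
m=p-1,\quad N=n-p,\quad r=|x|,\quad w=|\nabla u|,\quad d\mu=w^p\,dx\ \text{ on }D,
$$
and $f$ for $f(u)$. Constants depend only on $n$ and $p$. Those in Lemmas~\ref{geom}--\ref{bdry} are uniform for $n=10$ and $p\in[3/2,2]$.

On $D^*=(D\cup\Gamma)\cap\{w>0\}$ the equation is nondegenerate, so $u$ is of class $C^2\cap W^{3,2}_{\rm loc}$ there. On $D^*$ put
$$
\nu=\nabla u/w,\quad t=x\cdot\nu/r,\quad H=\dv\nu,\quad\kappa=\partial_\nu\nu,\quad\hh=m\kappa-H\nu .
$$
On $\Gamma\cap D^*$, $\nu$ is the inner normal. We have $D\nu=A+\kappa\otimes\nu$, with $A$ symmetric, $A\nu=0$, $\tr A=H$, and $\kappa\cdot\nu=0$. Also
\begin{equation}\label{gradw}
\nabla w=w(\kappa+q\nu),\qquad\text{where}\quad mq+H=-fw^{-m}.
\end{equation}
Let $F'=f$ with $F(0)=0$, let $P=\frac mpw^p+F(u)$, and let $V=w^p\nu$. Then \eqref{gradw} gives
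\begin{equation}\label{PV}
\nabla P=w^p\hh,\qquad DV=w^p\Big(D\nu+\frac pm\,\nu\otimes\hh\Big)-\frac pm\,fw\,\nu\otimes\nu .
\end{equation}

Let $\A=I+(p-2)\nu\otimes\nu$, $\langle z,z'\rangle=\A z\cdot z'$, $|z|_\nu^2=\langle z,z\rangle$, and $|D\nu|_\nu^2=\sum_i|\nabla\nu_i|^2_\nu$. The linearized operator $\mathcal L=\dv(w^{p-2}\A\nabla\,\cdot)+f'(u)$ annihilates $\partial_iu=w\nu_i$. Since $|\nu|=1$, this is equivalent to
\begin{equation}\label{lin}
w\mathcal Lw=w^p|D\nu|_\nu^2,\qquad\dv(w^p\A\nabla\nu_i)=-w^p|D\nu|_\nu^2\,\nu_i .
\end{equation}

\begin{remark}\label{crit}
The critical set can be ignored in integrations by parts. As in \cite{DS}, multiply the first equation in \eqref{lin} by $(1-\ve/w)_+\eta^2$, with $\eta\in C^1_c(B_1)$. The boundary term is bounded uniformly in $\ve$, since on $\Gamma$ we have $mw^{p-2}\partial_\nu w=-f(0)-Hw^m$ and $H$ is the curvature of $\Gamma$. Letting $\ve\to0$ we find
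$$
\int_{D^*}\big(w^{p-2}|\nabla w|^2+w^p|D\nu|^2\big)\eta^2\,dx<\infty .
$$
Hence the cutoffs $\chi_\ve=\min\{1,(w/\ve-1)_+\}$ satisfy $\int|\nabla\chi_\ve|^2\eta^2d\mu\to0$. It also follows that $P$ and $V$ are locally $W^{1,1}$ up to $\Gamma$, with zero derivatives a.e.\ on $\{w=0\}$.
\end{remark}

Let $\Sp$ be the space of bounded $\zeta\in W^{1,2}_{\rm loc}(D^*)$ that vanish near $\partial B_1$ and have $\int|\nabla\zeta|^2d\mu<\infty$. Let $\Sp_0$ consist of those that vanish on $\Gamma\cap D^*$. Write $\dv_TX=\dv X-\nu\cdot DX\nu$. Inserting $\chi_\ve$ and letting $\ve\to0$, we obtain three identities:
\begin{align}
\int\sum_i\langle\nabla\nu_i,\nabla Z_i\rangle\,d\mu&=\int|D\nu|_\nu^2\,\nu\cdot Z\,d\mu&&(Z\in\Sp^n,\ Z\parallel\nu\text{ on }\Gamma),\label{harm}\\
\int(\dv_TX+\hh\cdot X)\,d\mu&=0&&(X\in\Sp^n),\label{tang}\\
p\int fw\zeta\,dx&=\int(m\partial_\nu\zeta-H\zeta)\,d\mu&&(\zeta\in\Sp_0).\label{fw}
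\end{align}
The first follows from \eqref{lin}, and has no boundary term because $\sum_i\nu_i\nabla\nu_i=0$. The second is the integral of $\dv(w^pX_T)$, where $X_T=X-(X\cdot\nu)\nu$ is tangent to $\Gamma$. The third is the integral of $\dv(\zeta V)$. Combining \eqref{tang} with $\nabla P=w^p\hh$ gives
\begin{equation}\label{poho}
\int\nu\cdot DX\nu\,d\mu=0
\end{equation}
for Lipschitz divergence-free fields $X$ that are tangent to $\Gamma$ and vanish near $\partial B_1$.

Finally, \eqref{lin} gives $Q(w\zeta)=J(\zeta,\zeta)$, where
$$
J(\zeta,\zeta'):=\int\big(\langle\nabla\zeta,\nabla\zeta'\rangle-|D\nu|_\nu^2\,\zeta\zeta'\big)d\mu .
$$
So semi-stability implies $J(\zeta):=J(\zeta,\zeta)\ge0$ on $\Sp_0$. This is the geometric inequality of \cite{SZ,FSV}. It extends to the boundary, by a test function used in \cite{CFRS} for $p=2$.

\begin{lemma}\label{geom}
For every Lipschitz $\eta$ with compact support in $B_1$,
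$$
\int|D\nu|^2\eta^2\,d\mu\le C\int(|\nabla\eta|^2+\sigma^2\eta^2)\,d\mu .
$$
\end{lemma}

\begin{proof}
Only the boundary case needs proof. Let $\nn(x')$ be the inner normal of $\Gamma$, so that $|D\nn|\le C\sigma$, and let $h=\nu\cdot\nn$. Denote by $O$ any term bounded by
$$
C\int\big\{|D\nu||\eta|(|\nabla\eta|+\sigma|\eta|)+|\nabla\eta|^2+\sigma^2\eta^2\big\}d\mu .
$$
Identity \eqref{harm} with $Z=(h-2)\eta^2\nn$ gives
$$
\int|\nabla h|_\nu^2\,\eta^2d\mu=\int(h^2-2h)|D\nu|_\nu^2\,\eta^2d\mu+O .
$$
Since $(1-h)\eta\in\Sp_0$, we get $0\le J((1-h)\eta)=-\int|D\nu|_\nu^2\eta^2d\mu+O$. Young's inequality finishes the proof.
\end{proof}

We now use the dilation field. Let $X=x$ in the interior case, and $X=x+(x'\cdot\nabla\varphi-\varphi)e_n$ in the boundary case. Then $X$ is tangent to $\Gamma$, $|X-x|\le C\sigma r^2$, and $|DX-I|\le C\sigma r$. Put $\ell=X\cdot\nu$, which vanishes on $\Gamma$, and
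$$
I_a(t):=N-a+\Big(pa-\frac{a^2}4\Big)t^2-(p-2)\frac{a^2}4\,t^4 .
$$

\begin{lemma}\label{radial}
Let $0<a\le N$ and $0<\rho<1/2$. Let $\eta=\max\{r,\rho\}^{-a/2}\chi(r)$, where $\chi$ is a fixed cutoff equal to $1$ in $B_{1/2}$ and compactly supported in $B_1$. Then
$$
N\rho^{-a}\mu(B_\rho)+\int_{B_1\setminus B_\rho}I_a(t)r^{-a}d\mu+J(\ell\eta)\le C\mu(B_1)+C\sigma\int r^{1-a}d\mu .
$$
\end{lemma}

\begin{proof}
For $\zeta\in\Sp_0$, identity \eqref{harm} with $Z=\zeta X$ gives
\begin{align}
J(\ell,\zeta)&=\int\sum_i\big(\nu_i\langle\nabla X_i,\nabla\zeta\rangle-\zeta\langle\nabla\nu_i,\nabla X_i\rangle\big)d\mu\notag\\
&=\int(m\partial_\nu\zeta-H\zeta)\,d\mu+O\Big(\sigma\int r(|\nabla\zeta|+|D\nu||\zeta|)\,d\mu\Big).\label{Jl}
\end{align}
Take $\zeta=\ell\eta^2$, for which
$$
m\partial_\nu\zeta-H\zeta=\eta^2(m\,\nu\cdot DX\nu+\hh\cdot X)+m\ell\,\partial_\nu\eta^2 .
$$
Eliminate $\hh\cdot X$ by applying \eqref{tang} to $\eta^2X$. Since $J(\ell\eta)=J(\ell,\ell\eta^2)+\int\ell^2|\nabla\eta|_\nu^2\,d\mu$, we arrive at
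$$
J(\ell\eta)=-\int\Big\{N\eta^2+(1-pt^2)\,r(\eta^2)'-t^2\big(1+(p-2)t^2\big)r^2\eta'^2\Big\}d\mu
$$
up to an error bounded by $C\sigma\int r(\eta^2+r^2\eta'^2+r|D\nu|\eta^2)\,d\mu$. By Lemma~\ref{geom} for $r^{3/2}\eta$, this error is at most $C\sigma\int r^{1-a}d\mu$. The expression in braces equals $N\rho^{-a}$ in $B_\rho$, equals $I_a(t)r^{-a}$ in $B_{1/2}\setminus B_\rho$, and is bounded elsewhere.
\end{proof}

We shall also use the term $J(\ell\eta)$. Assume $N>0$ and put
$$
\E:=\int r^{-N}d\mu,\qquad e_j:=\int_{S_j}r^{-N}d\mu,\qquad S_j:=\{2^{-j-1}\le r<2^{-j}\}.
$$
Note that $\E=\sum_{j\ge0}e_j$ is finite, since $u\in C^1$. Let $\|\zeta\|^2=\int(|\nabla\zeta|^2+r^{-2}\zeta^2)\,d\mu$. For $j\ge1$ define
$$
R_j:=\sup\big\{J(\ell r^{-N/2},\zeta)^2:\ \zeta\in\Sp_0,\ \|\zeta\|\le1,\ \operatorname{supp}\zeta\subset\{2^{-j-2}<r<2^{-j}\}\big\}.
$$
Under the rescaling $cu(2^{-k}x)$, both $e_j$ and $R_j$ are multiplied by $c^p$ and their index is shifted by $k$.

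Take $a=N$ in Lemma~\ref{radial}. Let $\zeta_j$ be admissible for $R_j$ and supported outside $B_\rho$, with all $j$ of the same parity, and let $s_j=J(\ell\eta,\zeta_j)$. The supports are disjoint and $J\ge0$. The Cauchy--Schwarz inequality for $J$ therefore gives
$$
\sum s_j^2=J\Big(\ell\eta,\sum s_j\zeta_j\Big)\le CJ(\ell\eta)^{1/2}\Big(\sum s_j^2\Big)^{1/2}.
$$
Letting $\rho\to0$, we conclude that for some $c>0$
\begin{equation}\label{master}
\int I_N(t)\,r^{-N}d\mu+c\sum_{j\ge1}R_j\le C\mu(B_1)+C\sigma\E,
\end{equation}
where
\begin{equation}\label{IN}
I_N(t)=Nt^2\Big(p-\frac N4-(p-2)\frac N4\,t^2\Big).
\end{equation}

The next two lemmas pass from the radial derivative to the full gradient. The first is in the spirit of the Pohozaev identity on the half-sphere of \cite{BPV}.

\begin{lemma}\label{bdry}
In the boundary case, if $N\ge2$ and $\sigma$ is small enough, then
$$
\E\le C\int t^4r^{-N}d\mu+C\mu(B_1).
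$$
\end{lemma}

\begin{proof}
Suppose first that $\varphi=0$. For $0<\delta<1$ let
$$
s=\frac{x_n}r,\qquad\psi(s)=\frac s{s+\delta},\qquad g=r^{1-N}\psi(s),
$$
and consider the fields
$$
Y=\big(x\cdot\nabla g+(n-1)g\big)e_n-(\partial_ng)\,x,\qquad Z=(g-r^{1-N})e_n .
$$
For any function $g$ vanishing on $\Gamma$, this formula for $Y$ defines a divergence-free field tangent to $\Gamma$. For our $g$ we have $Y=pg\,e_n-(\partial_ng)x$ and
$$
r^N\nabla g=\psi'e_n+\big((1-N)\psi-s\psi'\big)x/r .
$$
Hence
\begin{align*}
r^N\nu\cdot DY\nu&=p\psi'\nu_n^2-\psi'(1-s^2)+(N-1)s\psi+O_\delta(|t|),\\
r^N\dv_TZ&=-\psi'\nu_n^2+\psi'(1-s^2)+(N-1)s(1-\psi)+O_\delta(|t|).
\end{align*}
The terms in $\nu_n^2$ cancel in the following combination. Using $s^2\psi'\le\delta$ and $N\ge2$, we get
\begin{equation}\label{comb}
r^N(\nu\cdot DY\nu+p\dv_TZ)\ge m\psi'+s-m\delta-C_\delta|t| .
\end{equation}
Since $(1-\psi)^2=\delta\psi'$, we also have
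\begin{equation}\label{comb2}
p\,r^N|\hh\cdot Z|\le C(1-\psi)\,r|D\nu|\le\frac m2\psi'+C\delta r^2|D\nu|^2 .
\end{equation}

Multiply $g$ (in the first formula for $Y$) and $Z$ by a radial cutoff equal to $1$ for $\rho\le r\le1/4$ and supported in $\rho/2\le r\le1/2$. Apply \eqref{poho} to $Y$ and \eqref{tang} to $Z$. By Lemma~\ref{geom}, the outer transition region contributes at most $C_\delta\mu(B_1)$. The inner one contributes at most $C_\delta\rho^{-N}\mu(B_{4\rho})$, which tends to $0$ with $\rho$. The same lemma gives $\int_{B_{3/4}}r^{2-N}|D\nu|^2d\mu\le C\E$. Finally, $\frac m2\psi'+s\ge c\delta^{1/3}$ on $[0,1]$, as one sees by separating $s\le\delta^{1/3}$ from $s\ge\delta^{1/3}$. So \eqref{comb} and \eqref{comb2} yield
\begin{equation}\label{bd}
c\delta^{1/3}\E\le C\delta\E+C_\delta\Big(\int|t|r^{-N}d\mu+\mu(B_1)\Big).
\end{equation}

For general $\varphi$, define the same fields as functions of $y=(x',x_n-\varphi(x'))$, and replace $Y$ by $Y+(Y'\cdot\nabla\varphi)e_n$, where $Y'=(Y_1,\dots,Y_{n-1})$. The change of variables preserves volume, so this field is divergence-free and tangent to $\Gamma$. The computations above hold up to errors $O_\delta(\sigma)$, which add $C_\delta\sigma\E$ to \eqref{bd}. Fix $\delta$ small, then $\sigma$ small, and use $|t|\le\ve+\ve^{-3}t^4$ with $\ve$ small.
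\end{proof}

In the interior case put $\tau_j=\int_{S_j}t^4r^{-N}d\mu$. Steps 1 and 2 of the next proof follow the strategy of \cite{HZZ} for $p=2$. Step 2 is a form of Allard's constancy lemma \cite{All}.

\begin{lemma}\label{inter}
Let $N>2$. For every $\delta>0$ there is $L$ such that, in the interior case,
$$
e_j\le\delta\sum_{|i|\le L}2^{-|i|}e_{j+i}+L\sum_{|i|\le L}(R_{j+i}+\tau_{j+i})\qquad\text{for all }j>L .
$$
\end{lemma}

\begin{proof}
Suppose this fails for $L=k$, for every $k$. Rescale so that $j=0$ and $\sum_{|i|\le k}2^{-|i|}e_i=1$. We obtain solutions $u_k$ in $B_{2^k}$ with $e_0\ge\delta$ and $\sum_{|i|\le k}(R_i+\tau_i)\le1/k$. On each compact annulus $K\subset\R^n\setminus\{0\}$,
\begin{equation}\label{seq}
\int_K(1+|D\nu_k|^2)\,d\mu_k\le C_K,\qquad|J(\ell r^{-N/2},\zeta)|\le o(1)\|\zeta\|\quad\text{if }\operatorname{supp}\zeta\subset K,
\end{equation}
by Lemma~\ref{geom} and a partition of unity. Moreover $\int_Kt^2d\mu_k\to0$. We often omit the index $k$, and pass to subsequences freely.

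\emph{Step 1. For $\zeta\in\Sp$ supported in $K$, $|\int fw\zeta\,dx|\le o(1)\|\zeta\|$.} Let $\eta=r^{-N/2}$. By \eqref{Jl} and \eqref{fw},
$$
p\int fw\zeta\,dx=J(\ell\eta,\zeta/\eta)-\int\Big(\ell\langle\nabla\eta,\nabla(\zeta/\eta)\rangle-\frac\zeta\eta\langle\nabla\eta,\nabla\ell\rangle\Big)d\mu .
$$
Here $\langle\nabla\eta,\nabla\ell\rangle=(\eta'/r)(x_T\cdot\nabla\ell+m\ell\,\partial_\nu\ell)$. Integrate the term $x_T\cdot\nabla\ell$ by parts, using $\dv(w^px_T)=w^p(n-1+\hh\cdot x)$. The last integral is then bounded by
$$
C\int_K|t|\big(|\nabla\zeta|+|\zeta|+|D\nu||\zeta|\big)d\mu .
$$
This is $o(1)\|\zeta\|$, because $J(\zeta)\ge0$ gives $\int|D\nu|^2\zeta^2d\mu\le C\|\zeta\|^2$.

\emph{Step 2. The fields $V_k$ converge in $L^1_{\rm loc}(\R^n\setminus\{0\})$.} Apply Step 1 to $\zeta=\phi\nu_i$ and $\zeta=\phi\nu_i\nu_j$, with $\phi$ smooth. For these, $\|\zeta\|\le C\|\phi\|$. By the Riesz representation theorem in $L^2(\mu)$, each of $fw\nu_i$ and $fw\nu_i\nu_j$ has the form $g_k+\dv G_k$ inside $K$, with $g_k,G_k\in L^2$ tending to $0$ in $L^1$.

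Let $v_k$ be $w_k^p$ or a component of $V_k$, multiplied by a fixed cutoff supported inside $K$. By \eqref{PV}, $\nabla v_k=b_k+\dv G_k'$, where $b_k$ is bounded in $L^1$, $G_k'\to0$ in $L^1$, and both are supported in $K$. Thus
$$
v_k=\Delta^{-1}\dv b_k+\Delta^{-1}\dv\dv G_k' .
$$
The first term is precompact in $L^1_{\rm loc}$. The second tends to $0$ as a distribution, and also in measure by the weak $(1,1)$ estimate for singular integrals. So $v_k$ converges to an integrable function in both senses. For $w_k^p\ge0$ this implies convergence in $L^1$, by Scheff\'e's lemma. Since $|V_k|=w_k^p$, the same follows for $V_k$.

\emph{Step 3. The limit.} Up to additive constants, $u_k\to u$ in $W^{1,p}_{\rm loc}(\R^n\setminus\{0\})$. The limit is nonconstant and satisfies $x\cdot\nabla u=0$. From now on $w,\nu,V$ refer to $u$. Let $\bar A$ and $\bar\kappa$ be weak $L^2_{\rm loc}$ limits of $w_k^{p/2}A_k$ and $w_k^{p/2}\kappa_k$, and let $\bar H=\tr\bar A$.

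For continuous $\Phi$ we have $w_k^{p/2}\Phi(\nu_k)\to w^{p/2}\Phi(\nu)$ in $L^2_{\rm loc}$. Hence $\bar A$ is symmetric, and $\bar A\nu=0$, $\bar\kappa\cdot\nu=0$ a.e.\ on $\{w>0\}$. By \eqref{PV} and Step 1,
$$
DV=w^{p/2}\Big(\bar A+\bar\kappa\otimes\nu+p\,\nu\otimes\bar\kappa-\frac pm\bar H\,\nu\otimes\nu\Big).
$$
Approximating by $(|V|+\ve)^{-1/2}V$, we see that $U:=w^{p/2}\nu$ belongs to $W^{1,2}_{\rm loc}$. On $\{w>0\}$,
$$
DU=\bar A+\bar\kappa\otimes\nu+\frac p2\,\nu\otimes\bar\kappa-\frac p{2m}\bar H\,\nu\otimes\nu,
$$
and $DU=0$ a.e.\ elsewhere. Consequently
$$
\dv(U\dv U-DU\,U)=(\dv U)^2-\tr\big((DU)^2\big)=-\Big(|\bar A|^2+p|\bar\kappa|^2+\frac{\bar H^2}m\Big)1_{\{w>0\}}\le0 .
$$
Test this with a radial $\phi\in C_c^\infty(\R^n\setminus\{0\})$, $\phi\ge0$, $\phi\not\equiv0$. Since $x\cdot U=0$, we have $x\cdot DU\,U=-|U|^2$. Also $|U|^2=w^p$ is homogeneous of degree $-p$. Therefore
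$$
0\ge-\int\frac{\phi'}r\,w^p\,dx=(N-2)\int\frac\phi{r^2}\,w^p\,dx>0,
$$
a contradiction.
\end{proof}

\begin{lemma}\label{keya}
Assume $N>2$, and that either $p\ge2$ and $n<n_p$, or $p<2$ and $n\le5p$. If $\sigma$ is small enough, every local solution satisfies $\E\le C\mu(B_1)$.
\end{lemma}

\begin{proof}
By \eqref{IN}, $I_N\ge N(p-mN/4)t^2$ if $p\ge2$, and $I_N\ge(2-p)N^2t^4/4$ if $p<2$ and $N\le4p$. In both cases $I_N\ge ct^4$ with $c>0$. So \eqref{master} gives
$$
\int t^4r^{-N}d\mu+\sum_jR_j\le C\mu(B_1)+C\sigma\E .
$$
In the boundary case we conclude by Lemma~\ref{bdry}. In the interior case, sum Lemma~\ref{inter} over $j>L$ with $\delta=1/6$, and bound $\sum_{j\le L}e_j$ by $C\mu(B_1)$. This gives $\E\le\frac12\E+C\mu(B_1)$.
\end{proof}

\section{Dimension ten for $p<2$}\label{s3}

In this section $n=10$, $p=2-\ve$ with $0<\ve<1/2$, and $f\ge0$. Now $N=8+\ve$, and \eqref{IN} gives
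\begin{equation}\label{I10}
I_N(t)=N\ve\,t^2\Big(\frac N4t^2-\frac54\Big)\ge N\ve\Big(\frac34-3(1-t^2)\Big).
\end{equation}
Thus $I_N$ is negative for small $t\ne0$, and we need to know that $\nabla u$ is mostly radial. This will come from the following rigidity property. We write $x=e^\tau\theta$ with $\theta\in S^9$, and $\nabla_S,\Delta_S$ for derivatives on the sphere.

\begin{lemma}\label{wave}
Let $u\in W^{1,2}_{\rm loc}(\R^{10}\setminus\{0\})$ be superharmonic and satisfy
\begin{equation}\label{weq}
3u_{\tau\tau}=\Delta_Su .
\end{equation}
Assume that $\int\nabla u\cdot DX\nabla u\,dx=0$ for every smooth divergence-free field $X$ with compact support in $\R^{10}\setminus\{0\}$. Then $u$ is radial.
\end{lemma}

\begin{proof}
Expanding in spherical harmonics, $u=c-\beta\tau+v$ with $v=\sum_{j\ge1}v_j$. Here $v_j$ has degree $j$ in $\theta$ and oscillates in $\tau$ with frequency $\omega_j=\sqrt{j(j+8)/3}$. The energy $\int_{S^9}(3v_\tau^2+|\nabla_Sv|^2)$ is finite and independent of $\tau$. Fix a harmonic $Y$ of degree $j\ge1$, and put $\lambda=j(j+8)$ and $y(\tau)=\int_{S^9}vY$. Then $y''=-\omega_j^2y$. We must show that $y=0$.

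For $h\in C_c^\infty(\R)$ and $b=(h'+2h)/\lambda$, the field $X=r^{-7}(hY\theta+b\nabla_SY)$ is divergence-free. For this field the hypothesis reads
\begin{align*}
\iint\Big\{(h'-7h)Yu_\tau^2&+(b'-8b+h)\,u_\tau\nabla_Sv\cdot\nabla_SY\\
&+hY|\nabla_Sv|^2+b\,\nabla_S^2Y(\nabla_Sv,\nabla_Sv)\Big\}d\theta\,d\tau=0 .
\end{align*}
Take $h=\chi(\tau/T)y'(\tau)$ with $\chi\in C_c^\infty(\R)$ and $\int\chi=1$. Divide by $T$ and let $T\to\infty$. This replaces $h$ by $y'$ and the integral in $\tau$ by a mean value, which we denote by a bar. Insert $u_\tau=-\beta+v_\tau$. The term in $\beta^2$ vanishes, since $\int_{S^9}Y=0$. The term linear in $v$ is
$$
-\beta\ \overline{2(y''-7y')y'+\big(y'''-6y''+(\lambda-16)y'\big)y}=8\beta\omega_j^2\,\overline{y^2}.
$$

We claim that the term quadratic in $v$ has mean zero. By conservation of energy we may truncate the series, so it suffices to consider the contribution of a pair $v_i,v_l$. Its spherical integrals are constant multiples of integrals $\int YY_iY_l$, with $Y_i,Y_l$ harmonics of degrees $i,l$. This follows by integrating by parts in
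\begin{align*}
2\nabla\phi\cdot\nabla\psi&=\Delta(\phi\psi)-\phi\Delta\psi-\psi\Delta\phi,\\
2\nabla^2Y(\nabla\phi,\nabla\psi)&=\nabla\phi\cdot\nabla(\nabla Y\cdot\nabla\psi)+\nabla\psi\cdot\nabla(\nabla Y\cdot\nabla\phi)-\nabla Y\cdot\nabla(\nabla\phi\cdot\nabla\psi).
\end{align*}
The integral $\int YY_iY_l$ vanishes if one of $i,j,l$ exceeds the sum of the other two. Otherwise each of $\omega_i,\omega_j,\omega_l$ is strictly less than the sum of the other two, because $\omega_k$ increases and $\omega_k/k$ strictly decreases with $k$. Then $\pm\omega_i\pm\omega_j\pm\omega_l\ne0$, and the mean in $\tau$ vanishes. This proves the claim.

Hence $\beta=0$ or $y=0$. If $\beta=0$, the nonnegative measure $-\Delta u$ has zero spherical means, so $u$ is harmonic. Then $y''+8y'=\lambda y$, and together with $y''=-\omega_j^2y$ this gives $y=0$.
\end{proof}

Put
$$
d_j:=\int_{S_j}(1-t^2)r^{-N}d\mu\ \text{ (interior case)},\qquad d_j:=\int_{S_j}t^2r^{-N}d\mu\ \text{ (boundary case)}.
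$$

\begin{lemma}\label{near2}
For every $\delta>0$ there is $L$ such that, if $\ve\le1/L$ and $\sigma\le1/L$, then
$$
d_j\le\delta\sum_{|i|\le L}2^{-|i|}e_{j+i}+L\sum_{|i|\le L}R_{j+i}\qquad\text{for all }j>L .
$$
\end{lemma}

\begin{proof}
Argue by contradiction and rescale as in Lemma~\ref{inter}. We obtain solutions $u_k$, all in the same case, with $\ve_k\to0$, $\sigma_k\to0$, $d_0\ge\delta$, and \eqref{seq}. Let $D_\infty$ be $\R^{10}\setminus\{0\}$ in the interior case and $\{x_{10}>0\}$ in the boundary case. Steps 1 and 2 take place on compact subsets of $D_\infty$.

\emph{Step 1. Compactness.} Since $f\ge0$, the equation and \eqref{fw} bound $f$ and $fw$ in $L^1$. By \eqref{gradw}, $|D^2u|\le Cw|D\nu|+Cfw^{2-p}$ on $\{w>0\}$. Together with \eqref{seq}, this gives
\begin{equation}\label{hess}
\int(1+w_k^{p_k-1})|D^2u_k|\,dx\le C .
\end{equation}
So $\nabla u_k$ and $V_k$ are bounded in $W^{1,1}$. Along a subsequence they converge in $L^1$ and a.e., to $\nabla u\in BV$ and $V=|\nabla u|\nabla u\in BV$. The limit $u$ is superharmonic. By \eqref{poho}, $\int\nabla u\cdot DX\nabla u\,dx=0$ for divergence-free $X\in C_c^\infty(D_\infty;\R^{10})$.

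\emph{Step 2. The limit solves \eqref{weq}.} Let $G=r^{-8}(I-4\,\theta\otimes\theta)$ and
$$
\W u:=\dv(G\nabla u)=r^{-10}(\Delta_Su-3u_{\tau\tau}).
$$
For $u_k$, put $z=x\cdot\nabla u$ and $\eta=r^{-N/2}$. We have $\mathcal Lz=p\Delta_pu$ on $\{w>0\}$, and so
$$
\mathcal L(z\eta)=p\eta\Delta_pu+2w^{p-2}\langle\nabla\eta,\nabla z\rangle+z\dv(w^{p-2}\A\nabla\eta).
$$
For $p=2$ the right-hand side is $r^{-4}(2\Delta u-8z_r/r-16z/r^2)=2r^4\W u$. In general,
$$
w\mathcal L(z\eta)=2r^4w^{p-1}\W u+O(\ve)\,w^{p-1}(|D^2u|+w).
$$
Let $\zeta=\phi(x)\Phi(\nu)$ with $\phi\in C_c^\infty(D_\infty)$ and $\Phi$ smooth. Then $\|\zeta\|\le C$, and $J(\ell\eta,\zeta)=-\int w\zeta\,\mathcal L(z\eta)\,dx+O(\sigma)$. Hence \eqref{seq} and \eqref{hess} give
\begin{equation}\label{res}
\Phi(\nu_k)\,w_k^{p_k-1}\,\W u_k\to0\quad\text{in the sense of distributions.}
\end{equation}

First take $\Phi=\nu_i$. For $C^2$ functions,
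\begin{equation}\label{mom}
\partial_iu\,\W u=\dv(\partial_iu\,G\nabla u)-\tfrac12\partial_i(G\nabla u\cdot\nabla u)+\tfrac12(\partial_iG)\nabla u\cdot\nabla u .
\end{equation}
Multiply by $w^{p-2}$. Moving this factor inside the derivatives costs $O(\ve)w^{p-1}|D^2u|$. So for the limit $u$, the right-hand side of \eqref{mom} vanishes as a distribution.

Next take $\Phi=1$. By \eqref{gradw},
$$
p\,w^{p-1}\W u=\dv\big((G\nu\cdot\nu)V\big)+O\big(w^p(1+|D\nu|)\big).
$$
The last term is equi-integrable, by \eqref{seq} and the $L^1$ convergence of $w_k^{p_k}$. So for the limit,
\begin{equation}\label{ent}
\dv\big((G\nu\cdot\nu)V\big)\in L^1_{\rm loc}.
\end{equation}

Now $\W u$ is a measure. We use the chain rule in $BV$, and the fact that the diffuse (non-jump) part of the derivative of a $BV$ function vanishes where its approximate limit is zero \cite[Theorem 3.96, Proposition 3.92]{AFP}. The quadratic expressions in \eqref{mom} are locally Lipschitz functions of $x$ and $V$, globally Lipschitz in $V$, and so belong to $BV$. By the fact just quoted, their diffuse derivatives agree on $\{|\nabla u|<M\}$ with those of truncations at height $M$, to which the chain rule applies. We find that $\nabla u$ times the diffuse part of $\W u$ is zero. That diffuse part also vanishes on $\{\nabla u=0\}$, hence everywhere.

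On the jump set, with unit normal $e$, we have $\nabla u^+-\nabla u^-=\gamma e$, and $\W u$ has density $\gamma\,Ge\cdot e$. The jump part of the right-hand side of \eqref{mom} gives
$$
\gamma\,(Ge\cdot e)\,(\nabla u^++\nabla u^-)=0 .
$$
Where the last factor vanishes, $\nabla u^\pm=\pm\gamma e/2$, and the jump part of \eqref{ent} gives $\gamma|\gamma|\,Ge\cdot e=0$. Thus $\W u=0$.

\emph{Step 3. Conclusion.} In the interior case $u$ is radial by Lemma~\ref{wave}. Since $V_k\to V$ in $L^1$, we get $d_0\to0$, a contradiction.

In the boundary case extend $u_k$ by zero. The limit $u\ge0$ belongs to $W^{1,2}_{\rm loc}(\R^{10}\setminus\{0\})$ and vanishes for $x_{10}<0$. We may therefore test \eqref{weq} with $\phi(\tau)(\theta_{10})_+$. It follows that $y(\tau)=\int_{S^9}u\,\theta_{10}\,d\theta\ge0$ solves $y''+3y=0$ on $\R$. So $y=0$ and $u=0$, and $\mu_k\to0$ on compact subsets of $D_\infty$.

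It remains to consider a strip $\{x_{10}-\varphi<s\}$. Apply \eqref{tang} to $(s-x_{10}+\varphi)_+\chi(r)e_{10}$, where $\chi\geq0$ is an annular cutoff equal to $1$ on $S_0$. By \eqref{seq},
$$
\int_{S_0\cap\{x_{10}-\varphi<s\}}(1-\nu_{10}^2)\,d\mu_k\le C(s+\sigma_k).
$$
In this set $t^2\le C(1-\nu_{10}^2+s+\sigma_k)$. Letting $k\to\infty$ and then $s\to0$, we again get $d_0\to0$.
\end{proof}

\begin{lemma}\label{keyb}
There is $p_0\in[9/5,2)$ such that, if $p_0<p<2$ and $\sigma$ is small enough, every local solution with $n=10$ and $f\ge0$ satisfies $\E\le C\mu(B_1)$.
\end{lemma}

\begin{proof}
Summing Lemma~\ref{near2} over $j$ gives
\begin{equation}\label{sumd}
\sum_jd_j\le3\delta\E+C_\delta\sum_jR_j+C_\delta\mu(B_1),
\end{equation}
with $C_\delta$ independent of $\ve$ and $\sigma$. In the interior case take $\delta=1/24$. Then \eqref{master}, \eqref{I10}, and \eqref{sumd} give
$$
\frac38N\ve\,\E+(c-C\ve)\sum_jR_j\le C\mu(B_1),
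$$
which proves the claim for small $\ve$.

In the boundary case, \eqref{master} and \eqref{I10} give $\sum R_j\le C\mu(B_1)+C(\ve+\sigma)\E$. Lemma~\ref{bdry} gives $\E\le C_0\sum d_j+C\mu(B_1)$, with $C_0$ absolute. Taking $\delta=1/(12C_0)$ in \eqref{sumd}, we get
$$
\E\le\tfrac14\E+C(\ve+\sigma)\E+C\mu(B_1).
$$
The claim follows for small $\ve$ and $\sigma$.
\end{proof}

\section{H\"older, Morrey, and $W^{1,q}$ estimates}\label{s4}

\begin{proof}[Proof of Theorem {\rm\ref{thm1}}]
(a), (b) We first show that local solutions with small $\sigma$ satisfy
\begin{equation}\label{decay}
\mu(B_R)\le CR^{\,n-p+p\alpha}\mu(B_1)\qquad\text{for }0<R\le1 .
\end{equation}
As in \cite{CFRS,CMS}, we may add variables on which $u$ does not depend. This preserves semi-stability, by Fubini's theorem, and \eqref{decay} for the new function implies it for $u$. So we may take $n$ to be the largest integer in the stated range. In case (a) this gives $N>3$. In case (b) it gives $n=10$, because $10<n_p<11$ for $9/5\le p<2$.

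Let $\E(R)=\int_{B_R}r^{-N}d\mu$. By Lemma~\ref{keya} or Lemma~\ref{keyb}, rescaled, there is $C_1>1$ such that for all $\vartheta\in(0,1)$
$$
\E(R)\le C_1R^{-N}\mu(B_R)\le C_1\big(\E(R)-\E(\vartheta R)\big)+C_1\vartheta^N\E(\vartheta R).
$$
Choosing $C_1\vartheta^N=1/2$ we get $\E(\vartheta R)\le\frac{C_1-1}{C_1-1/2}\,\E(R)$. Iteration gives $\E(R)\le CR^{p\alpha}\mu(B_1)$ for some $\alpha\in(0,1)$, and \eqref{decay} follows.

Now let $u$ solve \eqref{problem}. There is $R_0>0$, depending only on $p$ and $\Om$, such that balls of radius at most $R_0$ centered on $\partial\Om$ rescale to the boundary case with $\sigma$ as small as required. Let $x\in\overline\Om$ and $d=\operatorname{dist}(x,\partial\Om)$. If $R\ge d$, apply \eqref{decay} at a nearest boundary point. If $R<d$, apply it first in $B_d(x)$ and then at that boundary point. (Radii larger than $R_0/2$ need no estimate.) We obtain
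$$
\int_{B_R(x)}|\nabla u|^p\le CR^{\,n-p+p\alpha}\int_\Om|\nabla u|^p .
$$
Morrey's Dirichlet growth theorem, applied to the extension of $u$ by zero, gives \eqref{holder}.

(c) We have $I_a(1)=n-1-m(a/2-1)^2$, which vanishes for $a=a_*$, and
$$
I_a(t)-I_a(1)=\frac a4(1-t^2)\big[ma-4p+(p-2)at^2\big].
$$
If $p\ge2$, the bracket is nonnegative when $a\ge4p/m$. For $a=a_*$ this means $n\ge n_p$. If $3/2<p<2$, it is nonnegative when $(2p-3)a\ge4p$. For $a=a_*$ this means $n\ge1+9m/(2p-3)^2$. So $I_{a_*}\ge0$ under our hypotheses, and in particular $N-a_*=I_{a_*}(0)\ge0$.

For a local solution let $M=\sup_{\rho\le1}\rho^{-a_*}\mu(B_\rho)$, which is finite. A dyadic decomposition gives $\int r^{1-a_*}d\mu\le CM$. Hence Lemma~\ref{radial} yields $M\le C\mu(B_1)+C\sigma M$, and $M\le C\mu(B_1)$ for small $\sigma$. Combining interior and boundary balls as above, we get \eqref{morrey}.

By Poincar\'e's inequality, the mean oscillation of $u$ on $B_r(x)$ is then at most $Cr^{-(N-a_*)/p}\|\nabla u\|_{L^p(\Om)}$. Since $a_*=N$ exactly when $n=n_p$, this gives the BMO bound. Summing over dyadic radii gives \eqref{means}.

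(d) By Lemma~\ref{geom} and a covering, $\int_\Om|D\nu|^2d\mu\le C\mu(\Om)$. So $\|\nabla P\|_{L^1(\Om)}\le C\mu(\Om)$ by \eqref{PV}. Since $f$ is nonnegative and nondecreasing, $0\le F(u)\le uf(u)$. Also $\int_\Om uf(u)=\mu(\Om)$. Thus $\frac mpw^p\le P$ and $\|P\|_{W^{1,1}(\Om)}\le C\mu(\Om)$. Sobolev's inequality gives
\begin{equation}\label{rev}
\|\nabla u\|_{L^{pn/(n-1)}(\Om)}\le C\|\nabla u\|_{L^p(\Om)} .
\end{equation}

Let $\mathcal K$ be the set of all semi-stable solutions of \eqref{problem}, for all such $f$, with $\|\nabla u\|_{L^p(\Om)}\le1$. By \eqref{fw} and \eqref{PV}, the corresponding fields $V$ are bounded in $W^{1,1}_{\rm loc}(\Om)$. So any sequence in $\mathcal K$ has a subsequence whose gradients converge a.e. By \eqref{rev},
\begin{equation}\label{compact}
\mathcal K\text{ is precompact in }W^{1,p}_0(\Om).
\end{equation}
In particular, no sequence in $\mathcal K$ has $\|\nabla u_k\|_{L^p}=1$ and $\|u_k\|_{L^1}\to0$. By homogeneity, $\|\nabla u\|_{L^p(\Om)}\le C\|u\|_{L^1(\Om)}$. With \eqref{rev}, this proves (d).
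\end{proof}

\section{The extremal solution}\label{s5}

\begin{proof}[Proof of Theorem {\rm\ref{thm2}}]
Extend $f$ by $f(0)$ to negative arguments. The quantity
$$
M_\lambda^p:=\int_\Om|\nabla u_\lambda|^p=\lambda\int_\Om u_\lambda f(u_\lambda)
$$
increases with $\lambda$. Suppose that $M_\lambda\to\infty$ as $\lambda\uparrow\lambda^*$. By \eqref{compact}, along a subsequence $v_\lambda=u_\lambda/M_\lambda$ converges in $W^{1,p}_0(\Om)$ and a.e.\ to some $v\ge0$ with $\|\nabla v\|_{L^p}=1$. Choose $0\le\phi\in C^1_c(\Om)$ with $\int v\phi>0$. The equation gives
$$
\lambda\int_\Om\frac{f(M_\lambda v_\lambda)}{M_\lambda^{p-1}}\,\phi=\int_\Om|\nabla v_\lambda|^{p-2}\nabla v_\lambda\cdot\nabla\phi\le\|\nabla\phi\|_{L^p}.
$$
The left-hand side tends to infinity, by \eqref{hypf} and Fatou's lemma. This contradiction shows that $M_\lambda$ is bounded.

Now \eqref{rev} bounds $\nabla u_\lambda$ in $L^{pn/(n-1)}(\Om)$. Since $f(s)\le f(1)+sf(s)$ for $s\ge0$, and $f(u_\lambda)$ increases with $\lambda$, the functions $f(u_\lambda)$ are bounded in $L^1(\Om)$. By \eqref{compact} and monotone convergence, $u_\lambda\to u^*$ in $W^{1,p}_0(\Om)$ and $f(u_\lambda)\to f(u^*)$ in $L^1(\Om)$. Hence the weak form of \eqref{gelfand} and the estimates of Theorem~\ref{thm1} pass to the limit. When $u^*$ is bounded, it belongs to $C^1(\overline\Om)$ by \cite{Lie}.
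\end{proof}

\end{document}
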